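\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Thurston's spectral theorem without isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thurston's spectral theorem describes how a surface diffeomorphism stretches
isotopy classes of curves. We prove a spectral theorem for the curves
themselves, under one $C^\infty$ diffeomorphism or any integrable ergodic product
of them. Almost surely every smooth curve either grows subexponentially or has an
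exact exponential growth rate. These rates form a discrete nonrandom set, and
the rate of a curve is determined by the stable laminations that it crosses.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected smooth surface with a Riemannian metric. By a
\emph{path} we mean a continuous map $[0,1]\to M$, and by a \emph{curve} a
$C^\infty$ path, which need not be closed, simple or immersed. Length is denoted
by $\ell$. The length of an isotopy class is the infimum over its
representatives.

Thurston's classification of mapping classes has the following well-known
consequence.

\begin{thm}[{\cite[Theorem 5]{T88}}]\label{thm:thurston}
Suppose that $M$ is oriented and of genus at least two, and let $f$ be a
diffeomorphism of $M$. Then $\ell(f^n\alpha)^{1/n}$ converges for every isotopy
class $\alpha$ of essential simple closed curves, and only finitely many limits
occur.
\end{thm}

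Karlsson \cite{Ka14} took this as the start of a multiplicative ergodic theory
for surfaces. For integrable ergodic products of homeomorphisms he found a random
measured foliation $\mu$ such that all classes with $i(\mu,\alpha)>0$ grow at the
top rate. Horbez \cite{H16} obtained the lower rates for independent products.

These results depend only on mapping classes. They give no information about maps
isotopic to the identity, such as those produced by a moving fluid, although such
maps often stretch curves exponentially. For the actual length of a curve, the
known theorems mainly concern the largest rate. By Newhouse \cite{N88} and Yomdin
\cite{Y87}, the supremum over all curves of
$\limsup\frac1n\log^+\ell(f^n\gamma)$ is the topological entropy of a $C^\infty$
surface diffeomorphism $f$. Moncet \cite{Mo12} and Zang \cite{Za26} have versions
with lower limits. Zang also treats finite smoothness, and obtains a true limit
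for typical local unstable manifolds of transitive maps. Volume growth under
random maps was related to entropy by Kifer and Yomdin \cite{KY88}. For a given
curve, however, there is no subadditivity, the images may fold without bound, and
it is not clear that a growth rate exists.

In this paper we determine the growth of every curve. An ergodic cocycle
$f_n=g_ng_{n-1}\cdots g_1$ of $C^\infty$ diffeomorphisms of $M$ is a product whose
factors form a stationary ergodic sequence. We call it \emph{integrable} if
$\log^+\|g_1^{\pm1}\|_{C^r}$ has finite expectation for every $r$. Examples are
the powers of one diffeomorphism, any stationary ergodic choice among finitely
many, and the flows of smooth stochastic differential equations \cite{Ki88}.

\begin{thm}\label{thm:main}
Let $f_n$ be an integrable ergodic cocycle of $C^\infty$ diffeomorphisms of $M$.
There is a nonrandom sequence $\lambda_1>\lambda_2>\dots>1$, which is empty,
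finite, or convergent to $1$, such that almost surely the following holds. For
every curve $\gamma$ the limit
\[
\lambda(\gamma)=\lim_{n\to\infty}\max\{1,\ell(f_n\gamma)\}^{1/n}
\]
exists, and equals $1$ or one of the $\lambda_j$. Each $\lambda_j$ is the rate of
some embedded arc. The sequence is empty if the fiber topological entropy of the
cocycle is zero, and otherwise this entropy is $\log\lambda_1$.
\end{thm}

One null set serves for all curves, so $\gamma$ may depend on the whole sequence
of maps. We assume no independence, hyperbolicity or transitivity, and no
invariant area. For closed curves that are not null-homotopic the maximum with
$1$ can be dropped. As far as we know, the existence of the limit for every curve
is new even for a single diffeomorphism.

The next theorem identifies the rate of a given curve. We take the cocycle to be
two-sided, which can always be arranged by passing to the natural extension. An
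invariant measure $\mu$ then consists of probability measures $\mu_\omega$ on $M$,
indexed by the sample $\omega$ and carried to one another by the maps. If its
ergodic components have positive fiber entropy, then $\mu_\omega$-almost every
point $x$ has a one-dimensional stable manifold $W^s(\omega,x)$. Put
\[
i(\mu,\gamma)=\mu_\omega\{x:\gamma\text{ crosses }W^s(\omega,x)\}.
\]
Here crossing means meeting in a way that no small perturbation can remove. The
precise definition is in Section \ref{sec:main}.

\begin{thm}\label{thm:fine}
For the cocycle of Theorem \ref{thm:main} there are invariant measures
$\mu_1,\mu_2,\dots$, where the ergodic components of $\mu_j$ have fiber entropy
$\log\lambda_j$, such that almost surely, for every curve $\gamma$,
\[
\lambda(\gamma)=\max\big(\{1\}\cup\{\lambda_j:i(\mu_j,\gamma)>0\}\big).
\]
Moreover, for each $0<\epsilon<1$ there is an integer $r$ such that almost surely:
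\begin{enumerate}
\item[(a)] there is $C<\infty$ such that, for all curves $\gamma$ and all $n\ge1$,
\[
\ell(f_n\gamma)\le C\,(1+\|\gamma\|_{C^r})\,(\lambda(\gamma)+\epsilon)^n;
\]
\item[(b)] for each curve $\gamma$ with $\lambda(\gamma)>1$ there are $\eta>0$ and
$n_0$ such that
\[
\ell(f_n\sigma)\ge(\lambda(\gamma)-\epsilon)^n
\]
for all $n\ge n_0$ and all paths $\sigma$ within uniform distance $\eta$ of $\gamma$.
\end{enumerate}
\end{thm}

The stable laminations of the $\mu_j$ thus play the part of Thurston's foliations.
By (b), the exponential rate is unchanged if we minimize the length at each time
over a $C^0$ neighbourhood of $\gamma$ and then let the neighbourhood shrink. In
particular $\lambda(\gamma)$ is lower semicontinuous in the $C^0$ topology.

We also obtain an Oseledets theorem for the linear action of the cocycle on the
infinite-dimensional space of vector fields.

\begin{cor}\label{cor:fields}
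Almost surely, for every $C^\infty$ vector field $V$ on $M$ the limit
\[
\lambda(V)=\lim_{n\to\infty}\max\Big\{1,\int_M|Df_n\,V|\,d\mathrm{vol}\Big\}^{1/n}
\]
exists, and equals $1$ or one of the $\lambda_j$. The sets
$\{V:\lambda(V)\le\lambda_j\}$ form a filtration by closed linear subspaces.
\end{cor}

Integrals of this kind were compared with topological entropy by Klapper and
Young \cite{KlY95}, in connection with the dynamo problem, and by Kozlovski
\cite{Ko98}. If $M$ is oriented and $V$ is the Hamiltonian field of a function
$\theta$, the integral equals $\int|\nabla(\theta\circ f_n^{-1})|\,d\mathrm{vol}$.
So the corollary also gives the growth rate of the total variation of every
smooth passive scalar.

\medskip
\textbf{Method of proof:}

We define a lower growth rate $\rho$ that is stable under perturbation of the
curve. A curve crossing a typical stable manifold of a measure of entropy $h$ has
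$\rho\ge h$. This is Newhouse's argument \cite{N88} combined with the inclination
lemma, compare \cite{Za26}. The main step is the converse, Proposition
\ref{prop:control}: a curve gains almost no length near points whose stable
manifolds it does not cross. The reason is planar. If a short curve passes very
near three dynamically separated points of a Pesin set, it must cross the middle
one of their three stable manifolds. Yomdin's lemma turns this observation into
an upper bound by a Birkhoff sum, and convexity makes the bound simultaneous for
all curves. Discreteness comes from using the same bound in both directions of
time.

The idea of forcing topological intersections of invariant manifolds by Yomdin
theory is due to Buzzi, Crovisier and Sarig \cite{BCS22}. They showed that one
$C^\infty$ surface diffeomorphism has only finitely many homoclinic classes of
entropy above any positive level, which is the closest precedent for our
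discreteness statement. The argument here uses no periodic orbits, transversality
or symbolic dynamics.

\medskip
\textbf{Further comments:}

- No finite degree of smoothness of $\gamma$ suffices. Let $f$ be $C^\infty$ of
zero entropy, with a linear saddle $(x,y)\mapsto(2x,y/2)$. Fix disjoint subarcs of
a segment of the $y$-axis, and on the $j$th one insert about $2^{n_j/2r}$ smooth
oscillations of amplitude $2^{-n_j}$. At time $n_j$ they contribute length of
order $2^{n_j/2r}$. After finitely many insertions the curve is $C^\infty$, and so
grows subexponentially. If the $n_j$ increase fast enough, the limit curve is
therefore $C^r$, with lower rate $1$ and upper rate at least $2^{1/2r}$.

- The sequence $\lambda_j$ can be infinite. Take a diffeomorphism supported in
infinitely many disjoint discs, with positive entropy in each, whose restrictions
tend to the identity sufficiently fast.

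- Discreteness fails in dimension three. Entropy is continuous on $C^\infty$
surface diffeomorphisms \cite{K80,N89}. So for a smooth loop $f_t$ of nonconstant
entropy, the rates of curves under $(x,t)\mapsto(f_t(x),t)$ fill an interval.

- Theorem \ref{thm:main} does not contain Theorem \ref{thm:thurston}, since the
two measure different lengths. The isotopy rate of a simple closed curve is a
lower bound for $\lambda(\gamma)$. In particular the exponent of \cite{Ka14}, when
it exceeds $1$, is at most $\lambda_1$.

- For $C^r$ maps and curves one may ask whether the theorem holds for exponents
$\log\lambda$ above $\frac1r\lim\frac1n\log\|Df_n\|_\infty$. Our estimates do not
give this.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The cocycle is given by an invertible ergodic transformation $T$ of a Polish
probability space $(\Omega,p)$ and a Borel map
$g:\Omega\to\mathrm{Diff}^\infty(M)$, through
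\[
f_n(\omega)=g(T^{n-1}\omega)\cdots g(\omega).
\]
We omit $\omega$ when it is understood. Let $F(\omega,x)=(T\omega,g(\omega)x)$ be
the skew product on $X=\Omega\times M$. The fiber of a set $Y\subset X$ over
$\omega$ is written $Y_\omega$.

All metrics on $M$ are comparable, so we use the one induced by an embedding in
$\R^4$. We extend each diffeomorphism to a neighbourhood of $M$ by composing it
with the nearest point projection. For a curve or a diffeomorphism, $\|\cdot\|_r$
is the maximum of $1$ and the sup norms, on $[0,1]$ or on $M$, of the derivatives
of orders $1,\dots,r$. By the chain rule every $\log\|f_n\|_r$ is integrable. Put
$R=\int\log\|g\|_1\,dp$.

Let $d_n(x,y)=\max_{0\le k\le n}d(f_kx,f_ky)$. The closed balls for $d$ and $d_n$
are $B(x,t)$ and $B_n(x,t)$. Intervals $I\subset[0,1]$ are closed and may be
points. The subpath $\gamma|I$ is always reparametrized affinely by $[0,1]$.
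Finally, put
\[
\Lambda_n(\gamma)=1+\sum_{k=0}^n\ell(f_k\gamma).
\]

\subsection*{Facts from smooth ergodic theory}

General references are \cite{A98,KL06,LQ95}. Let $\cL=L^1(\Omega,p;C(M))$. The
probability measures on $X$ with marginal $p$ form a compact metrizable space for
the weak topology defined by $\cL$. Let $\cM$ be the compact convex subset of
$F$-invariant ones. A measure $\mu\in\cM$ has fiber measures $\mu_\omega$ and fiber
entropy $h(\mu)\le2R$, and almost all its ergodic components lie in $\cM$. By the
variational principle, the fiber topological entropy is the supremum of $h(\nu)$
over ergodic $\nu\in\cM$.

Given $\mu\in\cM$, let $h(z)$ be the fiber entropy of the ergodic component at
$z=(\omega,x)$. The random Brin--Katok formula \cite{Zh09,LZ26} says that for
$\mu$-a.e.\ $z$,
\begin{equation}\label{eq:BK}
h(z)=\lim_{t\to0}\liminf_{n\to\infty}-\frac1n\log\mu_\omega(B_n(x,t))
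=\lim_{t\to0}\limsup_{n\to\infty}-\frac1n\log\mu_\omega(B_n(x,t)).
\end{equation}
(The references give an invariant function with integral $h(\mu)$. Restricting
$\mu$ to invariant sets identifies it with $h(z)$.)

By Ruelle's inequality \cite{BB95} for $F$ and for $F^{-1}$, almost every point
with $h(z)>0$ has one positive and one negative Lyapunov exponent. We use the usual
Lyapunov charts \cite{LQ95,BRH17}, rescaled to the square $Q=[-1,1]^2$ with the
maximum norm. Thus there is an invariant Borel set $X_\mu$, of full measure in
$\{h>0\}$, and a Borel family of smooth charts $\Phi_z$, $z\in X_\mu$, with
$\Phi_z(0)=x$. They are $1$-Lipschitz on $Q$, and
\begin{equation}\label{eq:tempered}
\log\mathrm{Lip}(\Phi_{F^nz}^{-1})=o(|n|).
\end{equation}
The map $G_z=\Phi_{Fz}^{-1}\circ g(\omega)\circ\Phi_z$ is defined on $Q$. It is a
$C^1$-small perturbation of a diagonal linear map that expands the first
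coordinate and contracts the second, uniformly along the orbit of $z$. The
Hadamard--Perron argument gives the following, with $\kappa<1$ constant along
orbits.

\begin{enumerate}
\item[(P1)] For $0<t\le1$, $G_z$ maps $tQ$ into $\R\times(-t,t)$, and maps the
vertical sides of $tQ$ outside $tQ$.
\item[(P2)] The points whose forward orbit stays in $Q$ form a
$\frac12$-Lipschitz graph $v_1=w^s_z(v_2)$ through $0$, on which
$|G_zv|\le\kappa|v|$. The two sides of this graph in $Q$ are mapped to different
sides of the graph of $w^s_{Fz}$ in $\R\times[-1,1]$.
\item[(P3)] The local unstable manifold is a $\frac12$-Lipschitz graph
$v_2=w^u_z(v_1)$ through $0$. If a point and its first $n$ images lie in $Q$, the
last image is within vertical distance $2\kappa^n$ of the graph of $w^u_{F^nz}$.
\end{enumerate}

Let $W^s_t(z)$ and $W^u_t(z)$ be the images under $\Phi_z$ of the parts of these
graphs in $tQ$. For any $0<t\le1$ the global manifolds are the increasing unions
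\[
W^s(z)=\bigcup_{n\ge0}f_n(\omega)^{-1}W^s_t(F^nz),\qquad
W^u(z)=\bigcup_{n\ge0}f_n(T^{-n}\omega)W^u_t(F^{-n}z).
\]
They consist of the points exponentially asymptotic to $x$ in the future,
respectively the past, so they do not depend on the charts. They are $C^\infty$,
since all $C^r$ norms are log-integrable \cite[\S5]{R79}. An \emph{arc} of one of
them means a compact subarc, smoothly and regularly parametrized.

The inverse cocycle, with skew product $F^{-1}$, satisfies the same hypotheses. It
has the same invariant measures and entropies, with $W^s$ and $W^u$ exchanged.

\subsection*{Crossing}

Let $\cP$ be the space of paths with the uniform topology. We say that $\sigma'$
\emph{$\eta$-follows} $\sigma$ if there are an interval $I$ and a continuous
surjection $\varphi:I\to[0,1]$ with
\[
d\big(\sigma'(s),\sigma(\varphi(s))\big)<\eta\qquad(s\in I).
\]
This is an open condition on $(\sigma',\sigma)$. A path $\eta$-follows each of its
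subpaths, for every $\eta$. The relation is transitive if the errors are added,
because every subinterval of $[0,1]$ is the image under $\varphi$ of a subinterval
of $I$.

We say that $\sigma$ \emph{crosses} $\tau$, with margin $\eta>0$, if every path
that $\eta$-follows $\sigma$ meets every path that $\eta$-follows $\tau$. Crossing
(with some margin) is a symmetric open relation. It is preserved by homeomorphisms
of $M$ and by prolonging either path. A path crosses $W^s(z)$ or $W^u(z)$ if it
crosses one of its arcs.

\begin{lem}\label{lem:box}
Let $P$ be a closed square in a chart. Let $\Gamma$ be a continuous graph
$v_1=w(v_2)$ that joins the bottom of $P$ to the top and misses the vertical sides.
\begin{enumerate}
\item[(a)] A path in the interior of $P$ with endpoints on different sides of
$\Gamma$ crosses $\Gamma$.
\item[(b)] If a path $\sigma$ crosses a subarc $\tau$ of $\Gamma$ lying in the
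interior of $P$, then $\sigma$ has a subpath as in (a).
\end{enumerate}
\end{lem}

\begin{proof}
(a) Shorten $P$ slightly at the top and bottom, keeping the path in its interior.
Any path following it closely has a subpath in the interior with nearly the same
endpoints. Join these endpoints horizontally to the respective vertical sides. The
added segments stay a definite distance from $\Gamma$. A path following $\Gamma$
closely has a subpath near $\Gamma$ joining the bottom to the top. It must meet the
left-to-right path, and cannot do so on the added segments.

(b) Only finitely many components of $\sigma^{-1}(\operatorname{int}P)$ meet the
compact set $\sigma^{-1}(\tau)$. Suppose that on each of them $v_1-w(v_2)$ is either
everywhere $\ge0$ or everywhere $\le0$ along $\sigma$. Push $\sigma$ to the right or
to the left accordingly, by a small bump function that is positive on
$\sigma^{-1}(\tau)$. The new path misses $\tau$, a contradiction.
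\end{proof}

Call a Borel set $\cA\subset\Omega\times\cP$ \emph{robust} if it has two
properties. First, it is invariant under the bijection
$(\omega,\sigma)\mapsto(T\omega,g(\omega)\sigma)$. Second, for each
$\sigma\in\cA_\omega$ there is $\eta>0$ such that all paths that $\eta$-follow
$\sigma$ are in $\cA_\omega$. The next lemma is a topological form of the
inclination lemma.

\begin{lem}\label{lem:inclination}
Let $\cA$ be robust and $\mu\in\cM$. For $\mu$-a.e.\ $z=(\omega,x)\in X_\mu$, if some
arc of $W^u(z)$ belongs to $\cA_\omega$, then so does every path crossing $W^s(z)$.
\end{lem}

\begin{proof}
Let $z\in X_\mu$ and let $\sigma$ cross $W^s(z)$. We first show that, for every
$\eta>0$,
\begin{equation}\label{eq:follow}
f_n\sigma\ \ \eta\text{-follows}\ \ W^u_1(F^nz)\quad\text{for all large }n.
\end{equation}
After iterating we may assume that $\sigma$ crosses $W^s_{1/2}(z)$. By Lemma
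\ref{lem:box}(b) it has a subpath in the square $Q$ with endpoints on different
sides of the stable graph. By (P1) and (P2), the image of this subpath lies in
$\R\times(-1,1)$ and has endpoints on different sides of the next stable graph.
Orient it from left to right. Stop it at its first visit to $v_1=1$, if there is
one, and then start it at its last visit to $v_1=-1$, if there is one. We again have
a path in $Q$ with endpoints on different sides, and we repeat.

By (P2), each of the two ends is eventually cut. By (P1), an end that has been cut
is cut again at every later step. So for large $n$ we obtain a subpath of
$f_n\sigma$ joining the two vertical sides of $Q$. Now (P3) gives
\eqref{eq:follow}, with $\varphi$ given by the first coordinate.

Let $Z_\eta$ be the set of $z=(\omega,x)\in X_\mu$ such that every path that
$\eta$-follows $W^u_1(z)$ is in $\cA_\omega$. This set is coanalytic, hence
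$\mu$-measurable. If an arc of $W^u(z)$ is in $\cA_\omega$, then
$F^{-k}z\in Z_\eta$ for some $k$ and some rational $\eta>0$. By Poincar\'e
recurrence, almost every such $z$ has $F^nz\in Z_\eta$ for infinitely many $n>0$.
Then \eqref{eq:follow} and the invariance of $\cA$ give $\sigma\in\cA_\omega$.
\end{proof}

\subsection*{The lower bound}

For a path $\sigma$ define
\[
\rho(\omega,\sigma)=\sup_{\eta>0}\ \liminf_{n\to\infty}\frac1n
\log^+\inf\{\ell(f_n(\omega)\sigma'):\sigma'\ \eta\text{-follows }\sigma\}.
\]
The infimum is upper semicontinuous in $(f_n,\sigma)$, so $\rho$ is Borel. We have
$\rho(T\omega,g(\omega)\sigma)=\rho(\omega,\sigma)$, and $\rho$ does not increase on
passing to a subpath. By transitivity of following, the sets $\{\rho>b\}$ are
robust. Almost surely, every curve satisfies
\begin{equation}\label{eq:trivial}
\rho(\omega,\gamma)\le\liminf_{n\to\infty}\frac1n\log^+\ell(f_n\gamma)\le R.
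\end{equation}

For $z=(\omega,x)\in X_\mu$ put
\[
u(z)=\sup\{\rho(\omega,\tau):\tau\text{ an arc of }W^u(z)\}
=\sup_{k\ge0}\rho\big(T^{-k}\omega,W^u_1(F^{-k}z)\big).
\]
This is an invariant Borel function. For ergodic $\nu\in\cM$ with $h(\nu)>0$, let
$u(\nu)$ be its almost sure value.

\begin{lem}\label{lem:entropy}
Let $\nu\in\cM$ be ergodic and $0<c<h(\nu)$. For $z=(\omega,x)$ in a set of positive
$\nu$-measure there is an arc $\gamma$ of $W^u(z)$ with the following properties.
\begin{enumerate}
\item[(a)] $\rho(\omega,\gamma)\ge c$.
\item[(b)] There are a set $E$ with $\nu_\omega(E)>0$ and a Borel map $s:E\to[0,1]$
with $\gamma(s(y))\in W^s(\omega,y)$, such that the image $m$ under $s$ of the
normalized restriction of $\nu_\omega$ to $E$ satisfies
\[
m(I)\le C'e^{-cn}\Lambda_n(\gamma|I)
\]
for some constant $C'$, all $n$ and all intervals $I$.
\end{enumerate}
In particular $h(\nu)\le u(\nu)$.
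\end{lem}

\begin{proof}
Fix $c<c'<h(\nu)$. By \eqref{eq:BK}, \eqref{eq:tempered} and Lusin's theorem, there
are $0<t<1$, $C<\infty$ and a compact set $K\subset X_\nu$ of positive measure, on
which $\Phi_z$ and $w^s_z$ vary continuously in the $C^1$ topology, such that
\[
\nu_\omega(B_n(y,2t))\le Ce^{-c'n},\qquad
\mathrm{Lip}(\Phi^{-1}_{F^n(\omega,y)})\le Ce^{(c'-c)n}
\]
for all $(\omega,y)\in K$ and $n\ge0$. For almost every $z=(\omega,x)\in K$, the point
$x$ is in the support of $\nu_\omega|K_\omega$. Fix such a $z$ and let
$\gamma=W^u_{t/2}(z)$.

By Lemma \ref{lem:box}(a), $\gamma$ crosses $W^s_{t/2}(z)$. Hence for small $\eta$
the following holds for every $y$ in $E=K_\omega\cap B(x,\eta)$. The
$\eta$-neighbourhood of $\gamma$ lies in $\Phi_{(\omega,y)}(\operatorname{int}tQ)$,
and every path that $\eta$-follows $\gamma$ meets $W^s_{t/2}(\omega,y)$.

(a) Let $\sigma$ $\eta$-follow $\gamma$. Passing to a subpath, we may assume that it
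lies in the $\eta$-neighbourhood of $\gamma$. Choose a maximal set $E_n\subset E$
with pairwise $d_n$-distances greater than $2t$. It has at least
$\nu_\omega(E)e^{c'n}/C$ elements. For $y\in E_n$ choose a parameter at which $\sigma$
meets $W^s_{t/2}(\omega,y)$, and let $I_y$ be its component in
\[
\{s:f_k\sigma(s)\in\Phi_{F^k(\omega,y)}(tQ)\text{ for }0\le k\le n\}.
\]
The intervals $I_y$ are disjoint, so for large $n$ none is all of $[0,1]$. Thus at
one endpoint of $I_y$ some $f_k\sigma$, $1\le k\le n$, lies on the boundary of the
square $tQ$. By (P1) it lies on a vertical side, and $k=n$. So in the chart,
$f_n\sigma|I_y$ joins $\frac t2Q$ to the boundary of $tQ$. Summing over $y$ gives
\[
\ell(f_n\sigma)\ge\frac{\nu_\omega(E)e^{c'n}}{C}\cdot\frac{t}{2Ce^{(c'-c)n}}
\]
for large $n$, uniformly in $\sigma$. This proves (a).

(b) Let $s(y)$ be the first parameter at which $\gamma$ meets $W^s_{t/2}(\omega,y)$.
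Then $d_n(y,\gamma(s(y)))\le t/2$ for all $n$. We can cut $\gamma|I$ into at most
$\Lambda_n(\gamma|I)/t$ pieces of $d_n$-diameter at most $t$. The points $y\in E$
with $s(y)$ in a given piece are within $d_n$-distance $2t$ of each other, so their
measure is at most $Ce^{-c'n}$.
\end{proof}

Apply Lemma \ref{lem:entropy} to the ergodic components of $\mu$, and Lemma
\ref{lem:inclination} to the sets $\{\rho>b\}$ with $b$ rational. After removing an
invariant null set from $X_\mu$, we have for every $z=(\omega,x)\in X_\mu$
\begin{equation}\label{eq:lower}
h(z)\le u(z)\le\rho(\omega,\sigma)\qquad\text{whenever $\sigma$ crosses }W^s(z).
\end{equation}

\subsection*{The upper bound}

Given $r$ and $0<\delta\le1$, call a curve \emph{small} if its derivatives of orders
$1,\dots,r$ are bounded by $\delta$. We need Yomdin's lemma \cite{Y87} in the
following form. We include the proof because our maps have unbounded norms.

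\begin{lem}\label{lem:yomdin}
For every $\epsilon>0$ there are $r$, $\delta$ and, for arbitrarily large integers
$L$, measurable functions $N_L\ge1$ with $\int\log N_L\,dp\le\epsilon L$ and the
following property. For every $\omega$, every small curve $\sigma$ and every
$x\in M$, the set $\sigma^{-1}(B_L(x,\delta))$ is covered by at most $N_L(\omega)$
intervals $I$ such that $f_L\sigma|I$ is small.
\end{lem}

\begin{proof}
Here $C_r\ge1$ denotes constants depending only on $r$. Let $f$ be a diffeomorphism,
$y\in M$, and $\psi=(f\sigma-y)/\delta:[0,1]\to\R^4$. By the chain rule,
\[
|\psi^{(r)}|\le A:=C_r(\|f\|_1+\delta\|f\|_r).
\]
Cut $[0,1]$ into $\lceil A^{1/r}\rceil$ equal intervals. On each, after
reparametrization, $|\psi^{(r)}|\le1$, so $\psi$ is within $1$ of a polynomial $\pi$
of degree less than $r$. The set $\{|\pi|\le2\}$ contains $\{|\psi|\le1\}$ and consists
of at most $2r$ intervals. On each of these, after reparametrization, $|\psi|\le3$ and
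$|\psi^{(r)}|\le1$. By interpolation the intermediate derivatives are bounded by
$C_r$, and a further cut into $C_r$ pieces bounds them by $1$. Therefore
$(f\sigma)^{-1}(B(y,\delta))$ is covered by at most
\[
N(f):=C_r(\|f\|_1+\delta\|f\|_r)^{1/r}
\]
intervals on which $f\sigma$ is small.

Choose $r\ge2$ with $R/r<\epsilon/2$, and then $q$ with $\log C_r<\epsilon q/2$. By
dominated convergence, $\int\log N(f_q)\,dp<\epsilon q$ for small $\delta$. For a
multiple $L$ of $q$, apply the preceding step $L/q$ times and take
$N_L(\omega)=\prod_{k<L/q}N(f_q(T^{kq}\omega))$.
\end{proof}

Write $S_n\Psi=\sum_{k<n}\Psi\circ F^k$. Let $\cC$ be any set of pairs
$(\omega,\gamma)$ with $\gamma$ a curve; it need not be measurable. We say that a
nonnegative $\Psi\in\cL$ \emph{controls} $\cC$ if there are an integer $r$ and, for
a.e.\ $\omega$, numbers $e_n(\omega)=o(n)$ with the following property. Whenever
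$(\omega,\gamma)\in\cC$, $n\ge1$, $A>0$, and $m$ is a probability measure on $[0,1]$
with
\begin{equation}\label{eq:spread}
m(I)\le\Lambda_n(\gamma|I)/A\quad\text{for all intervals }I,
\end{equation}
we have
\begin{equation}\label{eq:control}
\log A\le\int S_n\Psi(\omega,\gamma(s))\,dm(s)+\log\|\gamma\|_r+e_n(\omega).
\end{equation}
The functions that control $\cC$ form a convex set.

Let $Y\subset X_\mu$ be an invariant Borel set. A pair $(\omega,\gamma)$
\emph{avoids} $Y$ if $\gamma$ crosses no $W^s(\omega,x)$ with $x\in Y_\omega$. This
property passes to subpaths and to the iterates $(T^n\omega,f_n\gamma)$.

\begin{prop}\label{prop:control}
Let $\mu\in\cM$, let $Y\subset X_\mu$ be an invariant Borel set, and let $\epsilon>0$.
The set of pairs avoiding $Y$ is controlled by a function $\Psi$ with
\[
\int\Psi\,d\mu\le\int_{X\setminus Y}h\,d\mu+5\epsilon.
\]
\end{prop}

\begin{proof}
\emph{Step 1: choices.} Take $r$ and $\delta$ from Lemma \ref{lem:yomdin}. Put
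$c_0=\epsilon$ and $c_j=j\epsilon$ for $j\ge1$. By \eqref{eq:BK} and the theorems of
Lusin and Egorov, there are disjoint compact sets $K_0,\dots,K_J\subset X$ such that:
\begin{itemize}
\item $K_0\subset Y$, and $\Phi_z$, $w^s_z$ are $C^1$-continuous in $z\in K_0$;
\item for $j\ge1$, $K_j\subset\{z\notin Y:c_j-\epsilon\le h(z)<c_j\}$, and
$\mu_\omega(B_L(x,\delta/4))\ge e^{-c_jL}$ on $K_j$ for all $L$ beyond a fixed bound;
\item the complement $K^*$ of their union is so small that
$\int_Z2\log\|g\|_1\,d\mu\le\epsilon$ for every set $Z$ with $\mu(Z)\le\mu(K^*)$.
\end{itemize}

Let $P=\frac{\delta}{16}Q$. By compactness of $K_0$ there is $\vartheta>0$ with the
following two properties for all $z=(\omega,x)\in K_0$. First,
$B(x,4\vartheta)\subset\Phi_z(\operatorname{int}P)$. Second, if $z'=(\omega,x')\in K_0$
and $d(x,x')\le4\vartheta$, then $W^s_{\delta/8}(z')$ contains an arc through $x'$
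which, in the chart $\Phi_z$, is a graph across $P$ as in Lemma \ref{lem:box}.

Let $L$ be a large integer as in Lemma \ref{lem:yomdin}, and put
\[
\zeta(\omega)=\min\{\vartheta,\delta/4\}\prod_{k<L}\|g(T^k\omega)\|_1^{-1}.
\]
Then $B(x,\zeta)\subset B_L(x,\delta/4)$ for every $x$. Hence $M$ is covered by at most
$e^{LD(\omega)}$ balls $B_L(\cdot,\delta)$, where $D=\frac1L\log(C_M\zeta^{-2})$ and
$C_M\ge1$ depends only on $M$. By the choice of $K^*$ and the invariance of $\mu$, we
may fix $L$ so large that the bounds on the $K_j$ apply and
\begin{equation}\label{eq:L}
\int_{K^*}D\,d\mu\le2\epsilon,\qquad J+2\le e^{\epsilon L},\qquad
2\lceil1/\vartheta\rceil\le e^{\epsilon L}.
\end{equation}

\emph{Step 2: covering.} Let $\sigma$ be small, and let $(\omega,\sigma)$ avoid $Y$. We
claim that for each $j$, the points of $\sigma$ within distance $\zeta$ of
$K_{j,\omega}$ are covered by at most $e^{c_jL}$ balls $B_L(\cdot,\delta)$.

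For $j\ge1$, take a maximal subset of $K_{j,\omega}$ with pairwise $d_L$-distances
greater than $\delta/2$. The balls $B_L(\cdot,\delta/4)$ around its points are
disjoint, so there are at most $e^{c_jL}$ of them. The corresponding balls of radius
$\delta$ cover the $\zeta$-neighbourhood of $K_{j,\omega}$.

For $j=0$, cut $\sigma$ into $\lceil1/\vartheta\rceil$ pieces of diameter at most
$\vartheta$, and let $\sigma'$ be one of them. Suppose that three points
$x_1,x_2,x_3\in K_{0,\omega}$ lie within distance $\zeta$ of $\sigma'$ and have
pairwise $d_L$-distances greater than $\delta/2$. Work in the chart of one of them.
The piece $\sigma'$ and the balls $B(x_i,\zeta)$ lie in the interior of $P$, and
$W^s_{\delta/8}(\omega,x_i)$ contains a graph $\Gamma_i$ across $P$ through $x_i$. The
three connected sets
\[
\Gamma_i\cup B(x_i,\zeta)\subset B_L(x_i,\delta/4)
\]
are disjoint. Number them so that $\Gamma_2$ lies between $\Gamma_1$ and $\Gamma_3$.
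Then $B(x_1,\zeta)$ and $B(x_3,\zeta)$ lie on different sides of $\Gamma_2$, and
$\sigma'$ meets both. By Lemma \ref{lem:box}(a), $\sigma$ crosses $W^s(\omega,x_2)$.
This is impossible, since $K_0\subset Y$.

So the points of $K_{0,\omega}$ within $\zeta$ of $\sigma'$ are covered by two balls
$B_L(\cdot,\delta/2)$. The points of $\sigma'$ within $\zeta$ of $K_{0,\omega}$ are then
covered by two balls $B_L(\cdot,\delta)$. The claim follows from \eqref{eq:L}.

\emph{Step 3: the function $\Psi$.} Define
\[
\Psi_0(\omega,x)=\min\Big\{D(\omega),\ \min_{0\le j\le J}
\Big(c_j+\frac{D(\omega)}{\zeta(\omega)}\,d(x,K_{j,\omega})\Big)\Big\},
\qquad
\Psi=\Psi_0+\frac1L\log\big((J+2)N_L\big),
\]
omitting the terms with empty $K_{j,\omega}$. These functions are continuous in $x$, and
$0\le\Psi_0\le D$, so $\Psi\in\cL$. Since $\Psi_0\le c_j$ on $K_j$, we get from
\eqref{eq:L}
\[
\int\Psi\,d\mu\le\sum_jc_j\mu(K_j)+4\epsilon\le\int_{X\setminus Y}h\,d\mu+5\epsilon.
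\]

Let $\sigma$ be as in Step 2. Apply Lemma \ref{lem:yomdin} to each ball in the $J+1$
covers of Step 2 and in the cover of $M$ from Step 1. Give an interval $I$ arising from
the $j$th cover the weight $a_I=e^{-c_jL}/((J+2)N_L)$. For the cover of $M$, use $D$ in
place of $c_j$. Then every $f_L\sigma|I$ is small, and
\begin{equation}\label{eq:weights}
\sum_Ia_I\le1,\qquad e^{-L\Psi(\omega,\sigma(s))}\le\sum_Ia_I\mathbf 1_I(s)
\quad\text{for all }s.
\end{equation}
Indeed, if $\Psi_0(\omega,\sigma(s))=D$, we use the cover of $M$. Otherwise the minimum
is attained at some $j$ with $d(\sigma(s),K_{j,\omega})<\zeta$ and $\Psi_0\ge c_j$, and
we use the $j$th cover.

\emph{Step 4: iteration.} Let $(\omega,\gamma)$ avoid $Y$, and let $n$, $A$, $m$ satisfy
\eqref{eq:spread}. Taking $I=[0,1]$ shows that $A\le\Lambda_n(\gamma)$, which handles
the finitely many $n<L$. So let $n\ge L$. Fix $0\le i<L$, and put
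$k_i=\lfloor(n-i)/L\rfloor$.

Cut $f_i\gamma$ into at most $C(\omega)\|\gamma\|_r$ small curves, where $C(\omega)$ does
not depend on $\gamma$, $i$ or $n$. Apply \eqref{eq:weights} to each of them, then to each
resulting small curve, and so on $k_i$ times, multiplying the weights. All these curves
avoid $Y$ in their respective fibers. We obtain intervals $I\subset[0,1]$ and weights
$b_I$ with
\[
\sum_Ib_I\le C(\omega)\|\gamma\|_r,\qquad
\exp\Big(-L\sum_{k<k_i}\Psi\big(F^{i+kL}(\omega,\gamma(s))\big)\Big)
\le\sum_Ib_I\mathbf 1_I(s),
\]
and $\ell(f_{i+kL}\gamma|I)\le1$ for $0\le k\le k_i$. Every time in $[0,n]$ is within $L$
of one of the times $i+kL$. Therefore
\[
\Lambda_n(\gamma|I)\le U_n:=1+(n+1)\max_{k<n,\,\pm}\|g(T^k\omega)^{\pm1}\|_1^L,
\]
and $\log U_n=o(n)$ almost surely, by integrability. By \eqref{eq:spread},
$m(I)\le U_n/A$. Integrating against $m$ and using Jensen's inequality, we get
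\[
\log A\le L\sum_{k<k_i}\int\Psi\big(F^{i+kL}(\omega,\gamma(s))\big)\,dm(s)
+\log\|\gamma\|_r+\log\big(C(\omega)U_n\big).
\]
Since $\Psi\ge0$, averaging over $i$ gives \eqref{eq:control}.
\end{proof}

We use Proposition \ref{prop:control} with two choices of $m$: normalized length, and
the measure of Lemma \ref{lem:entropy}(b).

\begin{prop}\label{prop:length}
Let $\cC$ be a set of pairs $(\omega,\gamma)$ and let $c>0$. Suppose that for every
$\mu\in\cM$ there is an invariant Borel set $Y\subset X_\mu$, avoided by all pairs in
$\cC$, with $\int_{X\setminus Y}h\,d\mu<c$. Then there are $c'<c$, an integer $r$ and,
for a.e.\ $\omega$, a constant $C(\omega)$ such that
\[
\ell(f_n\gamma)\le C(\omega)\|\gamma\|_r\,e^{c'n}\qquad
\text{for all }(\omega,\gamma)\in\cC\text{ and }n\ge1.
\]
\end{prop}

\begin{proof}
For each $\mu$ there is a function controlling $\cC$ whose $\mu$-integral is less than
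$c$. By compactness of $\cM$, finitely many such functions $\Psi_1,\dots,\Psi_k$ suffice
for all $\mu$. This means that the compact convex set
\[
\Big\{\Big(\int\Psi_1\,d\mu,\dots,\int\Psi_k\,d\mu\Big):\mu\in\cM\Big\}
\]
misses $[c,\infty)^k$. A separating hyperplane gives a convex combination $\Psi$ of the
$\Psi_j$ with $\max_{\mu\in\cM}\int\Psi\,d\mu<c$. It still controls $\cC$.

The next step is the semi-uniform ergodic theorem, see \cite{C06}. By Kingman's theorem,
$\frac1n\max_xS_n\Psi(\omega,x)$ converges almost surely and in mean to a constant $c''$.
Choose a measurable $x_n(\omega)$ attaining the maximum up to an error of $1$. Let $\pi_n$
be the image of $p$ under $\omega\mapsto(\omega,x_n(\omega))$. Any limit point $\mu$ of
$\frac1n\sum_{k<n}F^k_*\pi_n$ lies in $\cM$ and has $\int\Psi\,d\mu=c''$. Hence $c''<c$.

For a nonconstant curve $\gamma$, condition \eqref{eq:spread} holds with
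$A=\Lambda_n(\gamma)-1$ and
\[
dm=A^{-1}\sum_{k=0}^n|(f_k\gamma)'(s)|\,ds.
\]
So \eqref{eq:control} gives the assertion for any $c'\in(c'',c)$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $\nu_i\in\cM$ be ergodic measures of positive fiber entropy converging to $\mu$, and
let $Y\subset X_\mu$ be an invariant Borel set. Suppose that for every $i$, a.e.\ $\omega$
and $(\nu_i)_\omega$-a.e.\ $x$, no arc of $W^u(\omega,x)$ crosses any $W^s(\omega,y)$ with
$y\in Y_\omega$. Then
\[
\limsup_{i\to\infty}h(\nu_i)\le\int_{X\setminus Y}h\,d\mu.
\]
The same holds with $W^s$ and $W^u$ exchanged.
\end{prop}

\begin{proof}
Take $\Psi$ from Proposition \ref{prop:control}. Fix $\nu=\nu_i$ and $0<c<h(\nu)$. Apply
Lemma \ref{lem:entropy}(b) at a typical point $z=(\omega,x)$ of the set given there. Then
$(\omega,\gamma)$ avoids $Y$, and \eqref{eq:spread} holds for every $n$ with
$A=e^{cn}/C'$. So
\[
c\le\liminf_{n\to\infty}\frac1n\int S_n\Psi(\omega,\gamma(s))\,dm(s).
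\]
By Birkhoff's theorem, $\frac1nS_n\Psi(\omega,y)\to\int\Psi\,d\nu$ for
$\nu_\omega$-a.e.\ $y$. The limit is the same at the point $\gamma(s(y))$, whose orbit is
asymptotic to that of $y$. To see this, apply Birkhoff's theorem to the functions
\[
\omega\mapsto\sup_{d(y,y')\le1/k}|\Psi(\omega,y)-\Psi(\omega,y')|,
\]
whose integrals tend to $0$ as $k\to\infty$. The averages $\frac1nS_n\Psi(\omega,\cdot)$
are uniformly bounded, so we conclude that $c\le\int\Psi\,d\nu$.

Thus $h(\nu_i)\le\int\Psi\,d\nu_i\to\int\Psi\,d\mu$, and we let $\epsilon\to0$. The last
assertion is the same statement for the inverse cocycle, after removing an invariant
$\mu$-null set from $Y$.
\end{proof}

\subsection*{The spectrum}

For $a>0$, let $\cM_a$ be the set of ergodic $\nu\in\cM$ with $h(\nu)=u(\nu)=a$. Put
\[
\cE=\{a>0:\cM_a\ne\emptyset\}\subset(0,R].
\]

\begin{lem}\label{lem:discrete}
Let $\nu_i\in\cM$ be ergodic measures of positive fiber entropy such that $h(\nu_i)$ and
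$u(\nu_i)$ both tend to $a>0$. Then $a\in\cE$, and $u(\nu_i)=a$ for all large $i$. In
particular $\cE$ has no positive accumulation point.
\end{lem}

\begin{proof}
It suffices to treat the case where $\nu_i$ converges to some $\mu$. Let $b>a$. For large
$i$ we have $u(\nu_i)<b$. By \eqref{eq:lower}, Proposition \ref{prop:limit} then applies to
$Y=\{z\in X_\mu:u(z)>b\}$. Letting $b\downarrow a$, we obtain
\[
a\le\int_{\{z\in X_\mu:\,u(z)\le a\}}h\,d\mu.
\]
Since $h\le u$, this forces $h=u=a$ almost everywhere. So almost every ergodic component
of $\mu$ lies in $\cM_a$, and $a\in\cE$.

Now take $Y=\{z\in X_\mu:u(z)=a\}$, which has full measure. Suppose that $u(\nu_i)<a$ along
a subsequence. Arcs of $\nu_i$-typical unstable manifolds then have $\rho<a$. By
\eqref{eq:lower} for $\mu$, they cross no stable manifold of a point of $Y$. Proposition
\ref{prop:limit} gives $a\le0$, a contradiction.

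Suppose instead that $u(\nu_i)>a$ along a subsequence. Arcs of unstable manifolds of points
of $Y$ have $\rho\le a$. By \eqref{eq:lower} for $\nu_i$, they cross no $W^s(z)$ with
$z\in X_{\nu_i}$ and $u(z)=u(\nu_i)$. Crossing is symmetric, so the second form of
Proposition \ref{prop:limit} applies, and again gives $a\le0$.
\end{proof}

We can now finish the proof. For $b\ge0$, let $\beta(b)$ be the supremum of $h(\nu)$ over
ergodic $\nu$ with $h(\nu)>0$ and $u(\nu)\le b$, and let $\beta(b)=0$ if there is no such
$\nu$. By Lemma \ref{lem:entropy}, $\beta(b)\le b$.

Let $\cC$ be the set of pairs with $\rho(\omega,\gamma)\le b$. For any $\mu\in\cM$ these
pairs avoid $Y=\{z\in X_\mu:u(z)>b\}$, by \eqref{eq:lower}. The ergodic decomposition gives
$\int_{X\setminus Y}h\,d\mu\le\beta(b)$. So for every $c>\beta(b)$, Proposition
\ref{prop:length} provides $r$ such that almost surely
\begin{equation}\label{eq:upper}
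\rho(\omega,\gamma)\le b\quad\Longrightarrow\quad
\ell(f_n\gamma)\le C(\omega)\|\gamma\|_r\,e^{cn}\quad\text{for all }n\ge1.
\end{equation}

Fix $\omega$ for which \eqref{eq:trivial} holds, and \eqref{eq:upper} holds for all rational
$b\ge0$ and $c>\beta(b)$. Let $\gamma$ be any curve, and put $a=\rho(\omega,\gamma)$. For
every rational $b>a$,
\[
a\le\liminf_{n\to\infty}\frac1n\log^+\ell(f_n\gamma)
\le\limsup_{n\to\infty}\frac1n\log^+\ell(f_n\gamma)\le\beta(b)\le b.
\]
Hence the limit exists, and
\begin{equation}\label{eq:equal}
\log\lambda(\gamma)=\rho(\omega,\gamma).
\end{equation}
If $a>0$, the inequalities $\beta(b)\ge a$ give ergodic measures $\nu_i$ with
\[
a-1/i<h(\nu_i)\le u(\nu_i)<a+1/i.
\]
By Lemma \ref{lem:discrete}, $a\in\cE$. By the same lemma we can list $\cE$ as
$\log\lambda_1>\log\lambda_2>\cdots$, a sequence that is finite or tends to $0$.

Finally, let $\nu$ be ergodic with $h(\nu)>0$. For $\nu$-a.e.\ $z$, the number
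$u(z)=u(\nu)>0$ is a supremum of exponents of arcs of $W^u(z)$. These exponents lie in
$\cE\cup\{0\}$, so the supremum is attained and $u(\nu)\in\cE$. Taking $\nu\in\cM_a$ shows
that each $a\in\cE$ is almost surely the exponent of an embedded arc. For general $\nu$ we
get $h(\nu)\le u(\nu)\le\log\lambda_1$. Since every element of $\cE$ is the fiber entropy of
an ergodic measure, the variational principle gives the last assertion of Theorem
\ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:fine}}

Part (a) follows from \eqref{eq:upper} and \eqref{eq:equal}. Use finitely many closely
spaced rational values of $b$ in $[0,R+1]$, each with $c$ slightly larger than $b$. Part (b)
follows from \eqref{eq:equal} and the definition of $\rho$. It remains to construct the
measures.

Fix $j$ and let $a=\log\lambda_j$. Choose a sequence $\nu_1,\nu_2,\dots$ dense in $\cM_a$,
with repetitions allowed, and put
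\[
\mu_j=\sum_{k\ge1}2^{-k}\nu_k.
\]
We restrict $\omega$ to an invariant Borel set of full measure on which $g(\omega)$ carries
$(\mu_j)_\omega$ to $(\mu_j)_{T\omega}$. Since $u=a$ almost everywhere for $\mu_j$,
\eqref{eq:lower} shows that almost surely $i(\mu_j,\gamma)>0$ implies
$\rho(\omega,\gamma)\ge a$. We must show conversely that, almost surely, every curve with
$\rho(\omega,\gamma)=a$ has $i(\mu_j,\gamma)>0$.

Let $\cA=\{(\omega,\sigma):i(\mu_j,\sigma)>0\}$. This set is invariant. It is Borel, because
crossing is an open relation and $W^s(z)$ is exhausted by a sequence of arcs that are Borel
functions of $z$. If $\sigma\in\cA_\omega$, then for some $\eta>0$ the points whose stable
manifolds $\sigma$ crosses with margin $2\eta$ have positive outer measure. Every path that
$\eta$-follows $\sigma$ crosses these manifolds too. So $\cA$ is robust.

We claim that for each $\nu\in\cM_a$ and $\nu$-a.e.\ $z=(\omega,x)$, some arc of $W^u(z)$
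lies in $\cA_\omega$. This is an invariant Borel condition on $z$. If the claim is false, the
condition fails on an invariant Borel set $Y\subset X_\nu$ of full $\nu$-measure. Fix
$\omega$. Among all arcs of the manifolds $W^u(\omega,y)$, $y\in Y_\omega$, choose a countable
family that is dense in the topology of $\cP$. Each member crosses the stable manifolds of
only a $(\mu_j)_\omega$-null set of points. Since crossing is open, for
$(\mu_j)_\omega$-a.e.\ $x$ no arc of $W^s(\omega,x)$ crosses any $W^u(\omega,y)$ with
$y\in Y_\omega$. For a.e.\ $\omega$, the same then holds for $(\nu_k)_\omega$-a.e.\ $x$ and
every $k$. Choose a sequence from $\{\nu_k\}$, possibly constant, that converges to $\nu$. The
second form of Proposition \ref{prop:limit} gives $a\le0$. This contradiction proves the
claim.

Now let $\cC$ be the set of pairs with $\rho(\omega,\gamma)\le a$ and $i(\mu_j,\gamma)=0$, and
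let $\mu\in\cM$. Apply the claim to the ergodic components of $\mu$ that lie in $\cM_a$. By
Lemma \ref{lem:inclination}, for $\mu$-a.e.\ $z$ with $h(z)=u(z)=a$, every path crossing
$W^s(z)$ lies in $\cA_\omega$. Together with \eqref{eq:lower}, this shows that all pairs in
$\cC$ avoid an invariant Borel set $Y$ which agrees up to a $\mu$-null set with
\[
\{z\in X_\mu:u(z)>a\}\cup\{z\in X_\mu:h(z)=u(z)=a\}.
\]
Almost everywhere outside $Y$ we have $h<a$, so $\int_{X\setminus Y}h\,d\mu<a$. Proposition
\ref{prop:length}, with $c=a$, shows that almost surely all curves in $\cC$ have exponent
strictly less than $a$. Hence curves of exponent $a$ have $i(\mu_j,\gamma)>0$. There are only
countably many $j$, so the theorem follows. \qed

\subsection*{Additional arguments for vector fields}

Fix a sample for which Theorem \ref{thm:main} holds, and Theorem \ref{thm:fine} holds for all
rational $\epsilon$. Let $\phi_s$ be the flow of $V$, and put $\gamma_x(s)=\phi_s(x)$ for
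$0\le s\le1$. Then
\[
\int_M\ell(f_n\gamma_x)\,d\mathrm{vol}(x)
=\int_0^1\!\!\int_M|Df_n\,V|(\phi_sx)\,d\mathrm{vol}(x)\,ds.
\]
The Jacobians of the $\phi_s$ are bounded above and below. So this quantity is comparable to
$\int|Df_n\,V|\,d\mathrm{vol}$, with constants independent of $n$.

By Theorem \ref{thm:main}, the function $x\mapsto\lambda(\gamma_x)$ attains its maximum
$\lambda$ at some point $x_0$. The norms $\|\gamma_x\|_r$ are bounded in $x$, so Theorem
\ref{thm:fine}(a) bounds the integral above by a constant times $(\lambda+\epsilon)^n$. If
$\lambda>1$, Theorem \ref{thm:fine}(b) applies to $\gamma_x$ for all $x$ near $x_0$. It bounds
the integral below by a positive constant times $(\lambda-\epsilon)^n$ for large $n$. Thus the
limit exists, and
\[
\lambda(V)=\max_{x\in M}\lambda(\gamma_x).
\]
The sets $\{V:\lambda(V)\le\lambda_j\}$ are linear subspaces by the triangle inequality. They
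are closed in the space of smooth vector fields, because each $\gamma_x$ depends continuously
on $V$ and $\lambda(\gamma)$ is lower semicontinuous. This completes the proof of Corollary
\ref{cor:fields}. \qed

\begin{thebibliography}{BRH17}

\bibitem[A98]{A98} L. Arnold, \emph{Random Dynamical Systems}, Springer, 1998.

\bibitem[BB95]{BB95} J. Bahnm\"uller and T. Bogensch\"utz, A Margulis--Ruelle inequality
for random dynamical systems, \emph{Arch. Math.} 64 (1995).

\bibitem[BRH17]{BRH17} A. Brown and F. Rodriguez Hertz, Measure rigidity for random dynamics
on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem[BCS22]{BCS22} J. Buzzi, S. Crovisier and O. Sarig, Measures of maximal entropy for
surface diffeomorphisms, \emph{Ann. of Math.} 195 (2022).

\bibitem[C06]{C06} Y. Cao, On growth rates of sub-additive functions for semi-flows:
determined and random cases, \emph{J. Differential Equations} 231 (2006).

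\bibitem[H16]{H16} C. Horbez, The horoboundary of outer space, and growth under random
automorphisms, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem[Ka14]{Ka14} A. Karlsson, Two extensions of Thurston's spectral theorem for surface
diffeomorphisms, \emph{Bull. London Math. Soc.} 46 (2014); arXiv:1208.3735.

\bibitem[K80]{K80} A. Katok, Lyapunov exponents, entropy and periodic orbits for
diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).

\bibitem[Ki88]{Ki88} Y. Kifer, A note on integrability of $C^r$-norms of stochastic flows and
applications, in \emph{Stochastic Mechanics and Stochastic Processes}, Lecture Notes in Math.
1325, Springer, 1988.

\bibitem[KL06]{KL06} Y. Kifer and P.-D. Liu, Random dynamics, in \emph{Handbook of Dynamical
Systems}, vol. 1B, Elsevier, 2006.

\bibitem[KY88]{KY88} Y. Kifer and Y. Yomdin, Volume growth and topological entropy for random
transformations, in \emph{Dynamical Systems}, Lecture Notes in Math. 1342, Springer, 1988.

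\bibitem[KlY95]{KlY95} I. Klapper and L.-S. Young, Rigorous bounds on the fast dynamo growth
rate involving topological entropy, \emph{Comm. Math. Phys.} 173 (1995).

\bibitem[Ko98]{Ko98} O. Kozlovski, An integral formula for topological entropy of $C^\infty$
maps, \emph{Ergodic Theory Dynam. Systems} 18 (1998).

\bibitem[LZ26]{LZ26} Z. Lian and J. Zhang, The Brin--Katok local entropy formula for
non-compact random dynamical systems and an application, arXiv:2611.01896.

\bibitem[LQ95]{LQ95} P.-D. Liu and M. Qian, \emph{Smooth Ergodic Theory of Random Dynamical
Systems}, Lecture Notes in Math. 1606, Springer, 1995.

\bibitem[Mo12]{Mo12} A. Moncet, Real versus complex volumes on real algebraic surfaces,
\emph{Int. Math. Res. Not.} (2012); arXiv:1106.2074.

\bibitem[N88]{N88} S. Newhouse, Entropy and volume, \emph{Ergodic Theory Dynam. Systems}
8$^*$ (1988).

\bibitem[N89]{N89} S. Newhouse, Continuity properties of entropy, \emph{Ann. of Math.} 129
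(1989).

\bibitem[R79]{R79} D. Ruelle, Ergodic theory of differentiable dynamical systems,
\emph{Publ. Math. IH\'ES} 50 (1979).

\bibitem[T88]{T88} W. Thurston, On the geometry and dynamics of diffeomorphisms of surfaces,
\emph{Bull. Amer. Math. Soc.} 19 (1988).

\bibitem[Y87]{Y87} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).

\bibitem[Za26]{Za26} Y. Zang, Entropy formula for surface diffeomorphisms, arXiv:2602.10033.

\bibitem[Zh09]{Zh09} Y. Zhu, Two notes on measure-theoretic entropy of random dynamical
systems, \emph{Acta Math. Sin. (Engl. Ser.)} 25 (2009).

\end{thebibliography}

\end{document}
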